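\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newcommand{\bpr}{\par\noindent{\it Proof}. \ignorespaces}
\newcommand{\bprof}[1]{\par\noindent{\it Proof of #1}. \ignorespaces}
\newcommand{\epr}{\hfill$\square$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\A}{\mathcal A}

\begin{document}

\title{\bf Graphs of Totally Unimodular Polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the order of the largest diameter of a $d$-dimensional
polyhedron with a totally unimodular constraint matrix: it is
$\Theta(d^2)$. The previous upper bound was $O(d^3\log d)$. For integer
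matrices whose maximal minors are bounded by $\Delta$ we prove the bound
$O(\Delta d^2\log d)$, which is optimal in $\Delta$ for fixed $d\ge2$, and
we also bound the length of monotone paths polynomially. As an
application, planar and axial $l\times m\times n$ transportation
polytopes, with any set of entries prescribed to be zero, have diameter
$O(n\log n)$ when $l$ and $m$ are fixed.
\end{abstract}

\section{Introduction}

This paper bounds the diameters of the polyhedra that share the
arithmetic of transportation problems. De Loera, Kim, Onn and Santos
\cite{DKOS} proved a quadratic bound for axial $3$-way transportation
polytopes. They pointed out that the real difficulty lies in classes
closed under prescribing zeros, that is, under taking faces. We study two
such classes. Throughout,
\[
P=\{x\in\R^d: Ax\le b\}
\]
is non-empty, $A$ is an $f\times d$ matrix of rank $d$ with rows
$a_1,\dots,a_f$, and $b$ is an arbitrary real vector. We allow $P$ to be
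unbounded.

\begin{enumerate}
\item We call $P$ \emph{totally unimodular} if every minor of $A$ is
$0$ or $\pm1$. This class contains the $2$-way transportation polytopes,
all network flow polyhedra and their linear programming duals. A
polyhedron $\{x\ge0:Wx=b\}$ with $W$ totally unimodular takes this form
when it is written in its non-basic variables, and then $f-d$ is the rank
of $W$.

\item More generally, a \emph{basis} is a set $N$ of $d$ linearly
independent rows. The \emph{circuit imbalance} $\kappa\ge1$ of $A$ is the
largest absolute value of a coefficient that occurs when a row is
expressed in a basis (see \cite{ENV}). If $A$ is integral and its
$d\times d$ minors are at most $\Delta$ in absolute value, then
$\kappa\le\Delta$ by Cramer's rule. In particular $\kappa=1$ in the
totally unimodular case.
\end{enumerate}

The \emph{diameter} of $P$ is that of the graph formed by its vertices and
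bounded edges. We call $P$ \emph{non-degenerate} if exactly $d$
inequalities are tight at each vertex. Replacing $b$ by
$b+(\eps,\eps^2,\dots,\eps^f)$ for small $\eps>0$ gives a non-degenerate
polyhedron whose graph maps onto that of $P$. Under this map every edge is
either contracted or sent to a parallel edge with the same orientation.
Since $A$ is unchanged, we may assume non-degeneracy in all our upper
bounds.

Our main result is the following.

\begin{theorem}\label{thm:main}
Every totally unimodular polyhedron in $\R^d$ has diameter at most
$50\,d^2$. For every $d$ there is one of diameter at least
$\lfloor (d-1)^2/4\rfloor$.
\end{theorem}

The lower bound comes from Balinski's dual transportation polyhedra
\cite{Bal}; the upper bound is new. Table~\ref{tab} lists the earlier
upper bounds, of which the best that we know is due to Dadush and
H\"ahnle \cite{DH}. Even for dual network flow polyhedra, the bound of
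Borgwardt, Finhold and Hemmecke \cite{BFH} is cubic in $d$ in the worst
case. The spectral bound of \cite{NSS} is of a different kind, since it
also depends on $b$.

\begin{table}[htbp]
\centering
\begin{tabular}{|l|c|c|}
\hline
 & Totally unimodular & Minors at most $\Delta$\\ \hline
Dyer and Frieze \cite{DF} & $O(f^{16}d^3\log^3(fd))$ & \\ \hline
Bonifas et al.\ \cite{BDEHN} & $O(d^4\log d)$ & $O(\Delta^2d^4\log(\Delta d))$\\ \hline
\cite{BDEHN}, for bounded $P$ & $O(d^{3.5}\log d)$ & $O(\Delta^2d^{3.5}\log(\Delta d))$\\ \hline
Dadush and H\"ahnle \cite{DH} & $O(d^3\log d)$ & $O(\Delta^2d^3\log(\Delta d))$\\ \hline
This paper & $O(d^2)$ & $O(\Delta d^2\log d)$\\ \hline
\end{tabular}
\caption{Upper bounds on the diameter}\label{tab}
\end{table}

The method is presented in Section~\ref{sec:wide}. It also gives the
next three results, which are proved in Section~\ref{sec:three}.

\begin{theorem}\label{thm:kappa}
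If $A$ has circuit imbalance $\kappa$, then the diameter of $P$ is at most
\[
\min\bigl\{\,2\lceil\kappa d^2\log_2(2d)\rceil,\ \
7\kappa(f-d)(f-d+1)+4\,\bigr\}.
\]
\end{theorem}

Linear dependence on $\Delta$ cannot be avoided. The inequalities
$x_1+jx_2\le j^2$ for $j=0,\dots,\Delta$, together with $x_k\le 0$ for
$k\ge3$, have maximal minors at most $\Delta$ and define a polyhedron
whose graph is a path on $\Delta$ vertices.

For the next statement, recall that a $3$-way transportation polytope
consists of the non-negative $l\times m\times n$ tables with given sums
over all two-dimensional slices (the \emph{axial} case) or over all lines
(the \emph{planar} case).

\begin{theorem}\label{thm:tables}
Fix $l,m\ge2$. Every face of an axial or planar $l\times m\times n$
transportation polytope has diameter $O(n\log n)$, with a constant that
depends only on $l$ and $m$.
\end{theorem}

\begin{theorem}\label{thm:mono}
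Let $c$ be a linear function bounded above on $P$. From every vertex of
$P$ there is a path to a $c$-maximal vertex, with at most
$2\kappa^2d^4(1+\ln(2\kappa d))$ edges, along which $c$ strictly
increases.
\end{theorem}

The pivoting algorithms of \cite{BGR,DF,DH,EV} perturb the objective
function or allow it to decrease. We know of no earlier polynomial bound
on monotone paths that covers all totally unimodular polyhedra.

We end the introduction by placing these results relative to the Hirsch
bound $f-d$. This bound fails for general polytopes \cite{San}, and a
family of superpolynomial diameter has recently been announced by OpenAI
(see the account in \cite{CW}). Polynomial bounds do hold in general for
the weaker circuit diameter \cite{Nat}. For edge paths, the question is
therefore which structure of $A$ forces a small diameter, and how small.

\begin{enumerate}
\item A totally unimodular matrix has at most $d(d+1)$ distinct non-zero
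rows (Heller's theorem, see \cite{Sch}). The Hirsch bound would thus imply
that the diameter is at most $d^2$. Theorem~\ref{thm:main} proves this
consequence up to a constant factor.

\item By \cite{DO}, every rational polytope is a planar transportation
polytope and also a face of an axial one. This is why \cite{DKOS} singles
out these two families. For fixed $l$ and $m$, Theorem~\ref{thm:tables}
brings both within a logarithmic factor of a linear bound.

\item We do not prove the Hirsch bound itself for totally unimodular
polyhedra. It is known for network flow polytopes \cite{BDF} and dual
transportation polyhedra \cite{Bal}. Our bound in terms of $f-d$ is
quadratic. Also, the examples in Theorem~\ref{thm:main} are unbounded, so
a smaller bound may hold for polytopes.
\end{enumerate}

\section{Wide Cones and Diameters}\label{sec:wide}

Our approach builds on two earlier ideas. Bonifas et al.\ \cite{BDEHN}
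follow the volume of the normal cones reached by a breadth-first search.
Dadush and H\"ahnle \cite{DH} require each normal cone to contain a large
Euclidean ball, and control its boundary by translating it towards the
center of that ball. We combine the two and let the norm depend on $A$.
(A norm adapted to a lattice is used for a different graph in \cite{BD}.)
For Euclidean norms we also remove the logarithmic factor from the bound
of \cite{DH}. The remaining ingredient, a suitable Euclidean norm for
every totally unimodular matrix, is constructed in
Section~\ref{sec:main}.

\subsection{Normal cones and their width}

Let $P$ be non-degenerate. The rows tight at a vertex form a basis $N$,
and they generate the \emph{normal cone} $C$ of the vertex. The normal
cones meet face to face, and their union is the convex cone $\Sigma$
generated by all rows. We call their facets \emph{walls}. Two vertices are
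adjacent exactly when their normal cones share a wall.

For a basis $N$, let $(g_i)_{i\in N}$ be the dual basis, defined by
$a_k\cdot g_i=\delta_{ki}$ for $k\in N$. Then
\[
C=\{c: c\cdot g_i\ge0 \hbox{ for all } i\in N\},
\qquad\hbox{and}\qquad |a_j\cdot g_i|\le\kappa \ \hbox{ for all } j.
\]

A face of $P$ of dimension $k$ is a non-degenerate polyhedron defined, in
its affine hull, by the $f-d+k$ inequalities that are not tight on it. Its
bases correspond to the bases of $A$ that contain the $d-k$ tight rows.
Hence \emph{passing to a face does not increase $\kappa$}.

Let $\|\cdot\|$ be a norm on the space of linear functions, with unit ball
$B$ and dual norm $\|\cdot\|_*$. We say that $P$ is \emph{$R$-wide} for
this norm if every normal cone $C$ contains a ball $p_C+B$ with
$\|p_C\|\le R$. Necessarily $R\ge1$, since the origin is not interior to
$C$.

\begin{lemma}\label{lem:center}
The cone $C$ generated by a basis $N$ contains $p_C+B$, where
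\[
p_C=\sum_{i\in N}\|g_i\|_*\,a_i .
\]
\end{lemma}

\bpr For $u\in B$ and $i\in N$ we have
$(p_C+u)\cdot g_i=\|g_i\|_*+u\cdot g_i\ge0$. \epr

\begin{example}\label{ex}\rm
Let $m+n-1=d$ and consider the dual transportation polyhedron
\[
u_i-v_j\le -ij\quad(1\le i\le m,\ 1\le j\le n),\qquad v_1=0 .
\]
It is totally unimodular. Its normal cones form the staircase
triangulation of a product of two simplices, so its vertices correspond to
the monotone staircases from $(1,1)$ to $(m,n)$ in the $m\times n$ grid.
Adjacent staircases differ in one cell, so the areas below them differ by
one. The two extreme staircases are therefore at distance at least
$(m-1)(n-1)$, as in \cite{Bal}. Taking $|m-n|\le1$ gives the lower bound
of Theorem~\ref{thm:main}.
\end{example}

\subsection{Upper bounds via volume growth}

\begin{proposition}\label{prop:wide}
Let $P\subset\R^d$ be non-degenerate and $R$-wide for some norm.
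\begin{enumerate}
\item The diameter of $P$ is at most $2\lceil dR\log_2(2d)\rceil$.
\item If the norm comes from an inner product, the diameter of $P$ is at
most $7dR+4$.
\end{enumerate}
\end{proposition}

The case $d=1$ is trivial, so let $d\ge2$. For a normal cone $C$ and
$\eps>0$, define the layer
\[
L_\eps(C)=C\setminus\inte(C+\eps p_C).
\]
If $z\in\inte(C+\eps p_C)$, then $z+\eps B\subset\inte C$. So $L_\eps(C)$
contains every point of $C$ within distance $\eps$ of the boundary of $C$.
Note also that $C+\eps p_C\subset C$.

If $U$ is a union of normal cones, let $U^+$ be the union of these cones
and of all normal cones that share a wall with one of them.

\begin{lemma}\label{lem:layer}
Let $\mu$ be either the uniform probability measure on $\Sigma\cap B$ or a
Gaussian measure conditioned on $\Sigma$. Suppose that
$\mu(L_\eps(C))\le S\eps\,\mu(C)+O(\eps^2)$ for every normal cone $C$, as
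$\eps\to0$. Then every union $U$ of normal cones satisfies
\[
\mu(U+\eps B)-\mu(U)\le S\eps\,\bigl(\mu(U^+)-\mu(U)\bigr)+O(\eps^2).
\]
\end{lemma}

\bpr Two distinct walls meet in a face of dimension at most $d-2$. Since
they are polyhedra, a point within distance $\eps$ of both is within
distance $O(\eps)$ of their intersection. Hence the points within distance
$\eps$ of two distinct walls form a set of measure $O(\eps^2)$.

Let $z\in\Sigma\cap(U+\eps B)$ lie neither in this set nor in $U$. Let $C$
be a normal cone containing $z$, and let $u$ be a point of one of the
cones $C'$ of $U$ with $\|z-u\|\le\eps$. The segment $[z,u]$ meets the
boundaries of both $C$ and $C'$. It meets at most one wall, so this wall
is common to $C$ and $C'$. Thus $C$ is a cone of $U^+$ but not of $U$, and
$z\in L_\eps(C)$. Summing over these cones $C$ proves the lemma. \epr

We use the following form of the Gaussian isoperimetric inequality, due to
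Bakry and Ledoux \cite{BL} (see also \cite{Bob}). Let $\Phi$ and $\varphi$
be the standard normal distribution function and density. If $\mu$ is the
standard Gaussian measure conditioned on a convex set with non-empty
interior, and $B$ is the Euclidean unit ball, then for every Borel set $U$
and every $\eps>0$,
\begin{equation}\label{eq:gauss}
\mu(U+\eps B)\ge\Phi\bigl(\Phi^{-1}(\mu(U))+\eps\bigr).
\end{equation}

\bprof{Proposition~\ref{prop:wide}}
Fix a vertex, and let $U_j$ be the union of the normal cones of the
vertices at distance at most $j$ from it, so that $U_{j+1}=U_j^+$. Put
\[
w_j=\frac{\vol(U_j\cap B)}{\vol(\Sigma\cap B)},\qquad \rho_j=w_j^{1/d}.
\]
Two unions of normal cones, each with more than half of the volume, have a
cone in common. So if $w_j>1/2$ for every starting vertex, then the
diameter is at most $2j$.

(1) Let $\mu$ be uniform on $\Sigma\cap B$. For $\eps<1/R$, translation by
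$\eps p_C$ maps $C\cap(1-\eps R)B$ into $(C+\eps p_C)\cap B$. Therefore
\[
\mu(L_\eps(C))\le\bigl(1-(1-\eps R)^d\bigr)\mu(C)\le dR\eps\,\mu(C),
\]
and Lemma~\ref{lem:layer} applies with $S=dR$. On the other hand, the set
$(1-\eps)(U_j\cap B)+\eps(\Sigma\cap B)$ lies in $\Sigma\cap B$ by
convexity, and it lies in $U_j+\eps B$ because $U_j$ is a union of cones.
The Brunn--Minkowski inequality gives
\[
\mu(U_j+\eps B)\ge\bigl(\rho_j+\eps(1-\rho_j)\bigr)^d .
\]
Comparing the terms of first order in $\eps$, we obtain
\[
w_{j+1}\ge w_j(1+\xi_j),\qquad\hbox{where}\quad
\xi_j=\frac{1-\rho_j}{R\rho_j}.
\]
If $C=U_0$, then $C\cap B$ contains $(p_C+B)/(R+1)$. Thus
$\rho_j\ge\rho_0\ge1/(R+1)$, which means that $\xi_j\le1$. As
$\ln(1+\xi)\ge\xi\ln2$ for $0\le\xi\le1$,
\[
\rho_{j+1}\ge\rho_j\Bigl(1+\frac{\xi_j\ln 2}{d}\Bigr)
=\rho_j+\frac{\ln2}{dR}\,(1-\rho_j).
\]
Consequently
\begin{equation}\label{eq:rho}
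1-\rho_j<2^{-j/(dR)} .
\end{equation}
For $j=\lceil dR\log_2(2d)\rceil$ this gives $w_j\ge1-d(1-\rho_j)>1/2$.

(2) Choose orthonormal coordinates. Let $\gamma$ be the standard Gaussian
measure and let $\mu$ be $\gamma$ conditioned on $\Sigma$. Rotational
invariance gives $\mu(U_j)=w_j$. It also gives
$\int_C\|z\|\,d\gamma\le\sqrt d\,\gamma(C)$ for every cone $C$, because
the length and the direction of a Gaussian vector are independent. Hence
\[
\gamma(C+\eps p_C)=\int_C e^{-\eps p_C\cdot z-\eps^2\|p_C\|^2/2}\,d\gamma(z)
\ge\bigl(1-\eps R\sqrt d-\eps^2R^2/2\bigr)\gamma(C),
\]
and Lemma~\ref{lem:layer} applies with $S=R\sqrt d$. Write
$\eta=1/(R\sqrt d)$, and put $z_j=\Phi^{-1}(w_j)$ as long as $w_j\le1/2$.
Comparing the lemma with (\ref{eq:gauss}) to first order in $\eps$ yields
\begin{equation}\label{eq:z}
w_{j+1}\ge\Phi(z_j)+\eta\,\varphi(z_j).
\end{equation}

By (\ref{eq:rho}), $w_j\ge2^{-d}$ for $j\ge\lceil dR\rceil$. Take such a
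$j$ with $w_j\le1/2$. Since $\Phi(z)\le e^{-z^2/2}$ for $z\le0$, we have
$|z_j|\le\sqrt{2d\ln2}$. So $|z_j|\eta/2\le\sqrt{2\ln2}/2<\ln2$, and
\[
\Phi(z_j+\eta/2)-\Phi(z_j)\le\frac\eta2\,\varphi(z_j)\,e^{|z_j|\eta/2}
\le\eta\,\varphi(z_j).
\]
By (\ref{eq:z}), each step thus raises $\Phi^{-1}(w_j)$ by at least
$\eta/2$. After at most $2\sqrt{2\ln2}\,dR+1$ further steps we have
$w_j>1/2$. The diameter is therefore at most
$2\,(1+2\sqrt{2\ln2})\,dR+4\le7dR+4$. \epr

\section{Proofs of Theorems~\ref{thm:kappa}, \ref{thm:tables} and~\ref{thm:mono}}
\label{sec:three}

For $q\in\{1,2,\infty\}$ define
\[
\|c\|_{A,q}=\min\Bigl\{\|y\|_q:\ c=\sum_j y_ja_j\Bigr\}.
\]
The dual of this norm is $g\mapsto\|Ag\|_{q'}$, where $1/q+1/q'=1$.

\bprof{Theorem~\ref{thm:kappa}}
Take $q=1$. Then $\|g_i\|_*\le\kappa$, so the center in
Lemma~\ref{lem:center} has norm at most $\kappa d$.
Proposition~\ref{prop:wide}(1) gives the first bound.

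For the second bound put $h=f-d$. Any two vertices have at least $d-h$
tight rows in common, so they lie in a face of dimension $k\le h$. This
face is defined by $k+h$ inequalities, and its imbalance is at most
$\kappa$. Work in this face, with $q=2$. Each $g_i$ is orthogonal to $k-1$
rows, so $\|g_i\|_*^2\le\kappa^2(h+1)$. Hence
$\|p_C\|\le\kappa\sqrt{k(h+1)}\le\kappa(h+1)$, and
Proposition~\ref{prop:wide}(2) gives the bound $7\kappa h(h+1)+4$. \epr

A \emph{circuit} of a linear subspace of $\R^f$ is a non-zero vector in it
with minimal support. We say that $z$ \emph{conforms} to $x$ if
$z_jx_j>0$ whenever $z_j\ne0$. Every vector of the subspace is a sum of
circuits that conform to it (see \cite{ENV}).

\bprof{Theorem~\ref{thm:tables}}
A face has the form $\{x\ge0:Wx=b\}$, where $W$ is the transportation
matrix with some columns deleted. Parametrize it by $\ker W$, which has
dimension $d\le lmn$. The vectors $Ag_i$ are then circuits of $\ker W$ with
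one entry equal to $1$. Suppose that every circuit has an integer multiple
of $\ell_1$-norm at most $\Lambda$. Then $\|Ag_i\|_1\le\Lambda$, and so
the face is $\Lambda$-wide for $q=\infty$ by Lemma~\ref{lem:center}. By
Proposition~\ref{prop:wide}(1), it suffices to bound $\Lambda$ in terms of
$D=lm$. Such a bound is known \cite{SS}; we include a short argument.

Let $x$ be a circuit, and cut it into $n$ slices of size $l\times m$. In
the planar case each slice has zero line sums, so it is a positive
combination of signed cycles of $K_{l,m}$ that conform to it. In the axial
case each slice has total sum zero, so it is a positive combination of
conforming differences of two unit tables. Call these tables
\emph{pieces}. Each has entries $0,\pm1$ and lies in one slice.

The remaining equations say that $\pi(x)=0$. Here $\pi$ is the sum of the
slices in the planar case, and the vector of row and column sums of that
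sum in the axial case. The image of a piece under $\pi$ is a vector with
at most $D$ entries, all equal to $0$ or $\pm1$. The images of our pieces
satisfy a linear relation with positive coefficients. So some minimal
dependent subfamily, which has at most $D+1$ members, satisfies one as
well. By Cramer's rule and Hadamard's inequality its coefficients can be
taken to be positive integers not exceeding $D^{D/2}$.

The same combination of the pieces themselves is a non-zero integer vector
in $\ker W$ that conforms to $x$. It is therefore a multiple of $x$. Thus
we may take $\Lambda=(D+1)D^{D/2+1}$. \epr

For monotone paths we use the shadow vertex method and fix one inequality
at a time, as in \cite{BGR,DH}. The difference is that the objective
function is left unperturbed, and all the randomness is placed in the
normal cone of the starting vertex. In the rest of this section the norm
is $\|\cdot\|_{A,1}$ and $R=\kappa d$. The first lemma is a standard
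proximity argument.

\begin{lemma}\label{lem:prox}
Let $x^*$ be a vertex that maximizes $c$, where $\|c\|=1$. There is a row
$a_j$, tight at $x^*$, that is tight at every point of $P$ maximizing some
$c'$ with $\|c'-c\|<1/(\kappa d)$.
\end{lemma}

\bpr Write $c=\sum y_ia_i$ with $y_i\ge0$, summing over the $d$ rows tight
at $x^*$. Since $\sum y_i\ge1$, some $y_j$ is at least $1/d$. Suppose that
$x'$ maximizes $c'$ and that $a_j$ is not tight at $x'$. Then there is a
circuit $Ag$ of the column space of $A$ that conforms to $A(x'-x^*)$ and
has $a_j\cdot g=-1$. The rows orthogonal to $g$ have rank $d-1$, so $-g$
belongs to a dual basis, and $\|g\|_*\le\kappa$.

Rows tight at $x^*$ satisfy $a_i\cdot g\le0$, whence
$c\cdot g\le-y_j\le-1/d$. Rows tight at $x'$ satisfy $a_i\cdot g\ge0$, so
$-g$ is a feasible direction at $x'$, whence $c'\cdot g\ge0$. Therefore
$1/d\le(c'-c)\cdot g\le\kappa\|c'-c\|$. \epr

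\begin{lemma}\label{lem:near}
If $Y$ is uniformly distributed in a ball $o+B\subset\Sigma$, then $Y$ is
within distance $\eps$ of a wall with probability at most $dR\eps$.
\end{lemma}

\bpr We may assume that $\eps<1/R$. Let $B'=o+(1-\eps R)B$. Translation by
$\eps p_C$ maps $C\cap B'$ into $(C+\eps p_C)\cap(o+B)$. So the volume of
$L_\eps(C)\cap(o+B)$ is at most that of $C\cap((o+B)\setminus B')$. Summing
over $C$ bounds the probability by $1-(1-\eps R)^d\le dR\eps$. \epr

\bprof{Theorem~\ref{thm:mono}}
If $c=0$ there is nothing to prove, so let $\|c\|=1$. Note that
$c\in\Sigma$. Let $C$ be the normal cone of the starting vertex and choose
$Z$ uniformly in $p_C+B$. Put $T=2\kappa d(R+1)$ and follow the segment
$Z+tc$, $0\le t\le T$, which stays in $\Sigma$.

Almost surely the segment crosses walls only transversally and in their
relative interiors. The cones it visits then give an edge path in $P$.
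When the path moves from $x$ to $x'$, the affine function
$t\mapsto(Z+tc)\cdot(x'-x)$ passes from negative to positive values. Hence
$c\cdot(x'-x)>0$. The last vertex maximizes $c+Z/T$, and
$\|Z/T\|\le1/(2\kappa d)$. By Lemma~\ref{lem:prox} this vertex lies on a
facet that contains a $c$-maximal vertex.

Suppose that $Z+tc$ and $Z+(t+\delta)c$ lie in different cones. The second
point is at distance $\delta$ from the first, and it is a positive
multiple of $Z+tc-\delta Z/(t+\delta)$. So $Z+tc$ is within distance
$\delta\min\{1,(R+1)/t\}$ of a wall. Apply Lemma~\ref{lem:near} at the
points of a grid of mesh $\delta$ in $[0,T]$, and let $\delta\to0$. By
Fatou's lemma the expected length of the path is at most
\[
dR\int_0^T\min\Bigl\{1,\frac{R+1}t\Bigr\}\,dt
=dR(R+1)\bigl(1+\ln(2\kappa d)\bigr)
\le2\kappa^2d^3\bigl(1+\ln(2\kappa d)\bigr).
\]
Choose a path that is no longer than this, and continue inside the facet
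reached. At most $d$ such phases are needed. \epr

\section{The diameter of totally unimodular polyhedra}\label{sec:main}

In view of Proposition~\ref{prop:wide}(2), we need an inner product for
which $P$ is $O(d)$-wide. The norm $\|\cdot\|_{A,2}$ achieves this when
$f=O(d)$, but there may be about $d^2$ rows. The running example shows how
to proceed.

\begin{example}[Example~\ref{ex} continued]\rm
Use the standard inner product in the variables $u_i$, $v_j$. A basis is a
spanning tree of $K_{m,n}$, which we root at the node $v_1$. Up to sign,
$g_i$ is the indicator vector of the subtree below the edge $i$. The
numbers $\|g_i\|_*^2$ may all be of order $d$, but their sum over the
edges at any one node is at most $2d$. Apply the Cauchy--Schwarz
inequality to each coordinate of $p_C$. Since the degrees add up to $2d$,
we get $\|p_C\|^2\le2d\cdot2d$. So the polyhedron is $2d$-wide, and
Proposition~\ref{prop:wide}(2) is sharp up to a constant factor.
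\end{example}

We shall find a substitute for the nodes in an arbitrary totally
unimodular matrix. A finite spanning set $\A\subset\R^d$ is a
\emph{unimodular system} if all its bases have the same determinant up to
sign. Equivalently, the coordinates of its vectors in any one of its bases
form a totally unimodular matrix.

\begin{lemma}\label{lem:frame}
For every unimodular system $\A\subset\R^d$ there is a set $F\subset\R^d$
of at most $5d$ non-zero vectors such that $\A\cup F$ is a unimodular
system, and every non-zero $a\in\A$ has the form $\pm v$ or $\pm v\pm v'$
with distinct $v,v'\in F$.
\end{lemma}

The proof uses Seymour's decomposition theorem \cite{Sey} (see also
Chapter~13 of \cite{Ox}). It says that a regular matroid is graphic,
cographic or isomorphic to $R_{10}$, or else is a $1$-, $2$- or $3$-sum of
two regular matroids. Conversely, such sums of regular matroids are
regular. We restate this in coordinates. Call a set of non-zero vectors
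over $\mathbb F_2$ \emph{regular} if its matroid is regular. For subspaces
$V_1,V_2$ with $\dim(V_1\cap V_2)\le2$, write
$T=(V_1\cap V_2)\setminus\{0\}$. This set is empty, a point or a triangle.

\begin{itemize}
\item[(S1)] Let $E$ be a regular set that spans $V$ and is not graphic,
cographic or $R_{10}$. Then $V=V_1+V_2$ for proper subspaces with
$\dim(V_1\cap V_2)\le2$, and $E\subset E_1\cup E_2$, where $E_i$ is a
regular set that spans $V_i$ and contains $T$.
\item[(S2)] If $\dim(V_1\cap V_2)\le2$ and $E_i\subset V_i$ are regular
sets that contain $T$, then $E_1\cup E_2$ is regular.
\end{itemize}

In (S1), $E_i$ is the set of non-zero vectors of the $i$th summand. The
subspaces are proper because, by the definition of the sums, each summand
contributes more than $|T|$ elements to the simple matroid $E$. For (S2),
add parallel copies of the elements of $T$ before taking the sum.

\bprof{Lemma~\ref{lem:frame}}
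Put $s(r)=\max\{r,5r-10\}$. We first prove by induction on $r$ that for
every regular set $E$ spanning $\mathbb F_2^r$ there is a set $F$ of
non-zero vectors with
\[
|F|\le s(r),\qquad E\cup F\hbox{ regular},\qquad E\subset F\cup(F+F).
\]

If $E$ is graphic, then in suitable coordinates it consists of vectors
$e_i$ and $e_i+e_j$, and we take $F=\{e_1,\dots,e_r\}$. This covers all
regular sets of rank at most $3$, so let $r\ge4$. A simple cographic
matroid of rank $r$ has at most $3r-3\le5r-10$ elements, and $R_{10}$ has
rank $5$ and ten elements. In these two cases we take $F=E$.

Otherwise apply (S1), and let $r_i=\dim V_i$. Then $r_i\le r-1$ and
$r_1+r_2\le r+2$. Induction gives sets $F_i\subset V_i$ for $E_i$, and we
put $F=F_1\cup F_2$. By (S2) the set $(E_1\cup F_1)\cup(E_2\cup F_2)$ is
regular, and hence so is its subset $E\cup F$. If $r_1,r_2\ge3$, then
\[
|F|\le5(r_1+r_2)-20\le5r-10 .
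\]
If one of the two ranks is at most $2$, then $|F|\le s(r-1)+2\le5r-10$.
This completes the induction.

Now write $\A$ in one of its bases, discarding the zero vector and one
vector from each pair $\pm a$. Reduction modulo $2$ does not change the
matroid of a totally unimodular matrix. It therefore gives a regular set
$E$ that contains the unit vectors. Choose $F$ as above. Since $E\cup F$
is regular, its $0/1$ matrix has a totally unimodular signing. By Camion's
theorem, a totally unimodular signing is unique up to multiplying rows and
columns by $-1$ (see \cite{Ox} for both facts). So we may assume that this
signing agrees with $\A$ on $E$.

The signed vectors of $F$ form the required set. Indeed, if $a=v+v'$
modulo $2$, then the three signed vectors are minimally dependent over
$\R$. By unimodularity their relation has coefficients $\pm1$. \epr

A path in a tree contains at most two edges at any node. The next lemma
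replaces this fact.

\begin{lemma}\label{lem:four}
Write a unimodular system $\A$ in one of its bases $e_1,\dots,e_d$, and
let $u,v\in\A$ with $v\ne0$. Let $I$ be the set of indices $i$ for which
there is a sign $\sigma_i$ such that $w_i=v+\sigma_ie_i$ is zero or lies
in $\A\cup(-\A)$. Then at most four indices $i\in I$ have $u_i\ne0$.
\end{lemma}

\bpr The matrix with rows $u$ and $w_i$, $i\in I$, is totally unimodular.

Consider first the indices $i\in I$ with $v_i\neq0$. For them $w_i$ is
obtained from $v$ by setting the $i$th entry to zero. Three such indices
would give a submatrix that equals, up to the signs of its columns,
\[
\begin{pmatrix}0&1&1\\1&0&1\\1&1&0\end{pmatrix}.
\]
Its determinant is $2$, so there are at most two such indices.

Now let $I'$ consist of the indices $i\in I$ with $v_i=0$ and $u_i\ne0$.
Choose $k$ with $v_k\ne0$. For $J\subset I'$, the minor with rows $u$ and
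$w_i$ $(i\in J)$ and columns $J\cup\{k\}$ equals, up to sign,
\[
u_k-v_k\sum_{i\in J}\sigma_iu_i .
\]
Each term of the sum is $\pm1$. As $J$ varies, the largest and smallest
values of this expression therefore differ by $|I'|$. All the values lie
in $\{-1,0,1\}$, so $|I'|\le2$. \epr

\bprof{Theorem~\ref{thm:main}}
The lower bound is Example~\ref{ex}. For the upper bound, let $P$ be
non-degenerate and apply Lemma~\ref{lem:frame} to the rows of $A$. The set
$F$ spans $\R^d$, so
\[
\|g\|_*^2=\sum_{u\in F}(u\cdot g)^2,\qquad
\|c\|=\min\Bigl\{\|y\|_2:\ c=\sum_{v\in F}y_v\,v\Bigr\}
\]
are dual Euclidean norms. For each non-zero row $a_i$ fix an expression
$\pm v$ or $\pm v\pm v'$ as in that lemma, and write $i\sim v$ if $v$
occurs in it.

Let $C$ be a normal cone with basis $N$, and put
$N_v=\{i\in N:i\sim v\}$. Then $\sum_{v\in F}|N_v|\le2d$. In the basis
$N$, the $i$th coordinate of $u\in F$ is $u\cdot g_i\in\{0,\pm1\}$. If
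$i\in N_v$, then one of the vectors $v\pm a_i$ is zero or lies in
$F\cup(-F)$. Lemma~\ref{lem:four}, applied to the system formed by the
rows and $F$, shows that $\sum_{i\in N_v}(u\cdot g_i)^2\le4$ for all
$u,v\in F$. Summing over $u$, we find
\[
\sum_{i\in N_v}\|g_i\|_*^2\le4|F|\le20d\qquad\hbox{for every }v\in F.
\]

Substitute the chosen expressions for the rows into the center
$p_C=\sum_{i\in N}\|g_i\|_*a_i$ of Lemma~\ref{lem:center}. This gives
$p_C=\sum_vy_vv$ with $|y_v|\le\sum_{i\in N_v}\|g_i\|_*$. By the
Cauchy--Schwarz inequality,
\[
\|p_C\|^2\le\sum_{v\in F}|N_v|\sum_{i\in N_v}\|g_i\|_*^2\le40d^2 .
\]
Thus $P$ is $\sqrt{40}\,d$-wide for a Euclidean norm. By
Proposition~\ref{prop:wide}(2), its diameter is at most
$7\sqrt{40}\,d^2+4\le50d^2$. \epr

\noindent{\bf Remark:} Seymour's theorem serves only to remove the factor
$\log d$ from the first bound of Theorem~\ref{thm:kappa}. We do not know
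whether $O(\kappa d^2)$ holds for all matrices. The second bound of that
theorem shows that it does when $f=O(d)$.

\end{document}
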